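\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{\textbf{Graph Sparsification for Brooks' Theorem\\ in Logarithmic Space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Brooks' theorem, a graph of maximum degree $\Delta\ge3$ with no clique on $\Delta+1$ vertices can be colored with $\Delta$ colors. Such a coloring has been known to be computable in \textsf{NC} since the late 1980s. For unbounded $\Delta$, however, the known algorithms give no space bound below $O(\log^2 n)$.

We show that a \emph{Brooks coloring} can be found \emph{deterministically in $O(\log n)$ space}, for every $\Delta$. The main step is a logspace algorithm for \emph{$(\deg+1)$-list coloring}, with arbitrary degrees and arbitrary lists. Both problems can therefore be solved in $O(\log n)$ time on an EREW PRAM with polynomially many processors.

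Our starting point is the deterministic graph sparsification of Czumaj, Davies and Parter [SPAA'20]. We use it to build a step that shrinks palettes from size $D$ to size $D^{1/4}$ with only $O(\log D)$ bits of memory and randomness. We then run these steps at all scales at once, on one shared seed.
\end{abstract}

\section{Introduction}

Brooks' theorem \cite{Bro41} is the first result on graph coloring that goes beyond the greedy bound. If $G$ has maximum degree $\Delta\ge 3$ and contains no $K_{\Delta+1}$, then $\Delta$ colors suffice. Its usual proofs are sequential, and a partial $\Delta$-coloring need not extend to a full one. This has made $\Delta$-coloring a benchmark for parallel \cite{KN88,Kar89,HS90}, distributed \cite{PS95,GHKM18,FHM23} and streaming \cite{AKM22} algorithms.

Many of these algorithms rest on \emph{$(\deg+1)$-list coloring}, in which each vertex must be colored from its own list, and the list is longer than the degree of the vertex. The theme of this paper is \emph{how little memory these two problems require}.

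\paragraph{The logspace model.}
The input, an $n$-vertex graph and its lists, is read-only, and the output is write-only. The algorithm is deterministic and has $O(\log n)$ bits of work space. This is room for a constant number of vertex names. In particular, the algorithm cannot remember the colors it has chosen and must recompute them when needed. Logspace functions are closed under a constant number of compositions.

\paragraph{Known bounds.}
Luby's derandomized algorithms \cite{Lub86,Lub93} solve $(\deg+1)$-list coloring in $O(\log n)$ iterations. Each iteration is a logspace computation, which gives $O(\log^2 n)$ space. For low degrees, Biswas et al.\ \cite{BRS21} find maximal independent sets in $O(\Delta\log n)$ space. Recent deterministic parallel coloring algorithms \cite{GJ26,HM26} achieve linear work with polylogarithmic depth, but do not address work space.

Brooks coloring was placed in \textsf{NC} by Karchmer and Naor \cite{KN88}, Karloff \cite{Kar89}, and Hajnal and Szemer\'edi \cite{HS90}; see also \cite{PS95}. This gives polylogarithmic space. Sajith and Saxena \cite{SS96} achieved $O(\log n)$ EREW time when $\Delta$ is a constant. For general graphs we know of no published bound of $o(\log^2 n)$, on space or on deterministic EREW time, for either problem.

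\subsection{New results}

We place both problems in deterministic logspace.

\begin{theorem}[Brooks coloring]\label{thm:brooks}
Given $\Delta\ge3$ and a graph of maximum degree at most $\Delta$ with no $K_{\Delta+1}$, a proper $\Delta$-coloring can be found deterministically in $O(\log n)$ space.
\end{theorem}

\begin{theorem}[List coloring]\label{thm:list}
Given a graph in which every vertex $v$ has a list of more than $\deg(v)$ colors, a proper coloring from the lists can be found deterministically in $O(\log n)$ space.
\end{theorem}

The algorithms are uniform, and the constants do not depend on $\Delta$. Their running times are polynomials of very large degree, which we do not try to optimize.

\subsubsection{Our approach: sparsification at every scale}

Czumaj, Davies and Parter \cite{CDP20a} derandomize massively parallel algorithms by first \emph{sparsifying} the graph. In each of a constant number of stages they sample at a polynomially small rate with bounded independence. The rate is mild enough that all the local statistics needed later are concentrated. The randomized algorithm is then run on the sparse graph.

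We apply this idea to vertices and colors together. If palettes have size at most $D$, we split the instance into about $D^{0.1}$ \emph{groups} with disjoint colors, preserving local statistics. Each group runs a simple trial with its own short seed. The trial needs a guarantee only \emph{in expectation}, since summing over groups gives concentration. All of this takes $O(\log D)$ bits.

Three further ideas lead to the theorems.

\emph{A slack inequality.} We run two trials. The first creates spare colors. The second colors near-cliques by following min-hash pivots. We prove that, at every vertex, the expected number of neighbors that the second trial misses is at most a constant times the slack after the first. This holds for arbitrary degrees and lists, and it needs no decomposition of the graph. It yields a step that reduces palette sizes polynomially.

\emph{One seed for all scales.} There are $\Theta(\log\log n)$ scales of palette size, and clearing any one of them takes $\Theta(\log n)$ bits. We run all scales concurrently, on non-adjacent parts of the graph and with the same random bits. A weighted count of the vertices shows that $O(\log n)$ bits suffice in total. We then try all seeds.

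\emph{Reducing Brooks coloring to list coloring.} We use a constant number of calls to Theorem~\ref{thm:list}. For large $\Delta$, sparsification puts a spare color close to most vertices, and the remaining cliques are handled by merging vertices. For small $\Delta$, we group the colors into triples and reduce to cubic graphs.

\subsubsection{Implications to the PRAM}

A logspace computation can be simulated in $O(\log n)$ time on an EREW PRAM with polynomially many processors \cite{KR90}. Hence:

\begin{corollary}
Brooks coloring and $(\deg+1)$-list coloring can be solved deterministically in $O(\log n)$ time on an EREW PRAM with $n^{O(1)}$ processors.
\end{corollary}

\paragraph{Comparison with distributed coloring.}
Several of our ingredients come from distributed algorithms. Slack generation appears in \cite{EPS15}, synchronized trials in almost-cliques in \cite{HSS16,CLP18}, and multi-color trials in \cite{SW10}. Halld\'orsson et al.\ \cite{HKNT22} extended this toolkit to $(\deg+1)$-lists through a finer classification of the vertices; our slack inequality replaces that classification. Those algorithms use many random bits, and each of their rounds would cost us $\Theta(\log n)$ bits of memory.

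Splitting vertices and colors, while holding some vertices back, is from \cite{CFGUZ19,CDP20b}, and groups are combined with pseudorandomness in \cite{CDP21}. Sampling short lists is palette sparsification \cite{ACK19}, and pivots are from \cite{ACN08}. Degree classes are pipelined, in order to save rounds, in \cite{GGJ20,FGG23}. For Brooks coloring we borrow layering from \cite{PS95,GHKM18}, and the treatment of cliques according to their outside neighbors from \cite{AKM22,FHM23}. Dividing the colors into blocks with separate degree bounds goes back to Lov\'asz \cite{Lov66}.

\section{Preliminaries}

An \emph{instance} is a graph in which each vertex $v$ has a palette $P(v)$ of size $p(v)>d(v)$, where $d(v)$ is the degree. The \emph{slack} of $v$ is $s(v)=p(v)-d(v)$. We write $N(v)$ for the neighborhood and $N[v]=N(v)\cup\{v\}$.

A proper partial coloring leaves a \emph{residual instance}: delete the colored vertices, and remove their colors from the palettes of their neighbors. A \emph{sub-instance} is an induced subgraph with the same palettes. Neither operation increases a palette or a degree, and neither decreases a slack.

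We trim the input lists to size $d(v)+1$ and rename colors by rank, so names have $O(\log n)$ bits. A \emph{$D$-instance} has all palettes of size at most $D$. We always have $\log^{0.01}n\le D\le n$, so $\log\log n=O(\log D)$. Logarithms are to base 2, $n$ is sufficiently large, and we ignore rounding where it affects only constants.

\subsection{Local algorithms}

We must compose many steps with only $O(\log D)$ bits for each, so we cannot keep vertex names on the stack. As in Reingold's use of rotation maps \cite{Rei08}, we keep one global \emph{current vertex}. The edges at a vertex are numbered by \emph{ports}. A $D$-instance is accessed by three kinds of query:
\begin{itemize}
\item return the degree and the palette size of the current vertex;
\item move along a given port, and return the port that leads back;
\item evaluate a logspace predicate of the seed, of $O(\log D)$ given bits, and of the names of $O(1)$ vertices and colors. Each of these is addressed by a walk of $O(1)$ ports and, for a color, a palette position.
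\end{itemize}
The last query lets us compare colors and evaluate hash functions. A \emph{local algorithm of cost $S$} has a seed of at most $S$ bits and defines a proper partial coloring for every seed. It computes the outcome at the current vertex (``uncolored'', or a palette position) with $S$ bits of memory besides what the queries use, and it restores the current vertex.

A \emph{simple rule} is a computation with $O(1)$ nested loops over the ports and palette positions within constant distance of the current vertex. It needs $O(\log D)$ bits.

\begin{lemma}\label{lem:compose}
Let $A$ and $B$ be local algorithms of costs $S_A$ and $S_B$. On a $D$-instance:
\begin{enumerate}
\item[(i)] Running $A$, and then running $B$ with a fresh seed on a sub-instance of the residual instance, costs $S_A+S_B+O(\log D)$.
\item[(ii)] Running $A$ and $B$ with the same seed on two disjoint, non-adjacent sub-instances costs $\max\{S_A,S_B\}+O(\log D)$.
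\end{enumerate}
Here the sub-instances are selected by simple rules, and may be $D'$-instances with $D'\le D$.
\end{lemma}

\begin{proof}
In (i), we answer a query of $B$ by translating its ports and palette positions into those of the given instance. To find the $j$-th surviving neighbor or color, we scan the candidates and call $A$ at nearby vertices. The return port after a move is found in the same way. The counters take $O(\log D)$ bits and are released once the query is answered. The position of $B$'s seed takes $O(\log\log n)$ bits. In (ii), only one of the two algorithms is called for any given vertex.
\end{proof}

Queries to the input take $O(\log n)$ space. So, given its seed, a local algorithm of cost $O(\log n)$ runs in logspace.

\subsection{Families of almost independent hash functions}

\begin{lemma}[\cite{NN93,AGHP92}]\label{lem:hash}
A seed of $r=O(k+\log(1/\delta)+\log\log n)$ bits generates $n^{O(1)}$ bits, any $k$ of which are within total variation distance $\delta$ of uniform. Each bit is computable in $O(r+\log n)$ space.
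\end{lemma}

We cut the output into \emph{words} of $O(\log D)$ bits, indexed by vertices and colors. A \emph{short seed} has $O(\log D)$ bits and makes any ten words $D^{-20}$-close to uniform. Every expectation that we compute under a short seed is a sum of at most $D^{10}$ terms, each depending on at most ten words. The resulting errors are negligible, as are the errors from reducing words modulo numbers up to $D^2$, and we omit them.

The next lemma is a form of the moment bound of \cite{BR94}.

\begin{lemma}\label{lem:tail}
Let $\log\log n=O(\log t)$ and $\log t\le\ell\le t^{0.05}$, and let $C$ be a constant. An $O(\ell)$-bit seed generates words of $O(\log t)$ bits with the following property. Let $Z$ be a sum of at most $t$ terms in $[0,1]$, where each term depends on at most two words and no word is used twice. Let $\mu$ be its mean under uniform words. Then $|Z-\mu|\le t^{0.6}$ with probability at least $1-2^{-C\ell}$.
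\end{lemma}

\begin{proof}
Take an even $k=\Theta(\ell/\log t)$ with a large constant; then $k\le t^{0.1}$. Use Lemma~\ref{lem:hash} to make any $2k$ words $t^{-k}$-close to uniform. For uniform words, Hoeffding's inequality gives $\E(Z-\mu)^k\le(kt)^{k/2}$. This moment is a sum of at most $t^k$ products in $[-1,1]$, each depending on at most $2k$ words, so the generator changes it by at most 2. By Markov's inequality the failure probability is at most $2(k/t^{0.2})^{k/2}\le2t^{-0.05k}$.
\end{proof}

\subsection{Sparsification into groups}

In Sections~\ref{sec:slack} and~\ref{sec:list}, \emph{with high probability} means with probability $1-D^{-C}$, for a constant $C$ of our choice. When analyzing a vertex, we may thus assume $D^{O(1)}$ such statements at once. This covers all vertices and colors within constant distance of it.

Let $K\in[D^{0.1},2D^{0.1})$ be a power of two. To run a procedure \emph{in groups}, we hash every vertex and every color to one of $K$ groups. Group $g$ consists of its vertices, with their palettes restricted to its colors. We write $A_g$ for the part of a set $A$ in group $g$, and $d_g,p_g$ for degrees and palette sizes in the group. A second, independent hash function gives each group a seed $\sigma_g$ of $O(\log D)$ bits, with which it runs the procedure. Groups have disjoint colors, so they never conflict. Lemma~\ref{lem:tail} with $\ell=\log D$, applied with $t=O(D)$ and with $t=K$, gives the following.

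\begin{lemma}[Sparsification]\label{lem:groups}
The two hash functions take $O(\log D)$ bits, and each of the following holds with high probability.
\begin{enumerate}
\item[(i)] For fixed weights in $[0,1]$ on $O(D)$ vertices or colors, each group receives a $1/K$ fraction of the total weight, up to an additive $O(D^{0.6})$.
\item[(ii)] Fix the groups and functions $F_g(\sigma_g)\in[0,O(D/K)]$. Then $\sum_gF_g=\sum_g\E F_g\pm O(D^{0.96})$, where the expectations are over uniform $\sigma_g$.
\end{enumerate}
\end{lemma}

In particular, suppose that, given the groups, each neighbor $u$ of $v$ stays uncolored with probability at most $f(u)$. Then with high probability $v$ keeps at most $\sum_uf(u)+O(D^{0.96})$ neighbors.

\paragraph{Roadmap.}
Section~\ref{sec:slack} colors instances with large slack. Section~\ref{sec:list} removes the assumption on slack and proves Theorem~\ref{thm:list}. Section~\ref{sec:brooks} proves Theorem~\ref{thm:brooks}.

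\section{Coloring with large slack at cost $O(\log D)$}\label{sec:slack}

In this section we prove the following.

\begin{theorem}\label{thm:slack}
There is a local algorithm of cost $O(\log D)$ which, on a $D$-instance in which every vertex has slack at least $D^{0.99}$, colors each vertex with probability at least $1-1/D$.
\end{theorem}

\begin{algorithm}[H]
\caption{Outline of the algorithm for large slack}
\begin{algorithmic}
\State Run the slack trial in groups
\State Run the pivot trial in groups \Comment{now $d(v)=O(s(v))$}
\State Hash the vertices into $O(1)$ classes
\For{each class}
\State Run sampled greedy in groups, 13 times \Comment{now $d(v)\le s(v)/\log^2D$}
\State Run the multi-trial
\EndFor
\end{algorithmic}
\end{algorithm}

Every step uses fresh seeds and fresh groups. Every step also checks for conflicts before it colors a vertex, and a vertex for which an instruction is undefined does nothing. So the coloring is proper for all seeds.

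\paragraph{Potential slack.}
In Sections~\ref{sec:gen}--\ref{sec:ineq}, the symbols $N,P,d,p,s$ without a group subscript refer to the instance before the first trial. Let $x_u=1/p(u)\le D^{-0.99}$. Fix a vertex $v$ and write $N=N(v)$. For a color $c$, let $N_c=\{u\in N:c\in P(u)\}$ and
\[
W_c=\sum_{u\in N_c}x_u,\qquad Y_c=\sum_{u\in N_c}\ \sum_{u'\in N_c\setminus N[u]}x_ux_{u'} .
\]
Note that $\sum_cW_c=d(v)$. Call $c$ \emph{light} if $c\in P(v)$ and $W_c\le4$. Define
\[
h=\sum_{c\text{ not light}}W_c,\qquad Y=\sum_{c\text{ light}}Y_c,\qquad \Gamma_v=s(v)+h+Y .
\]

\subsection{Generating slack}\label{sec:gen}

Let $\gamma=1/10$. In the \emph{slack trial}, a vertex $u$ of group $g$ proposes at most one color, and proposes each $c\in P(u)_g$ with probability $\gamma Kx_u$. It keeps $c$ unless a neighbor $u'$ with $p(u')\ge p(u)$ also proposes $c$.

\begin{lemma}\label{lem:gen}
With high probability, after the slack trial $v$ has slack $\Omega(\Gamma_v)$, and at most $d(v)/5+O(D^{0.96})$ of its neighbors are colored.
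\end{lemma}

\begin{proof}
By Lemma~\ref{lem:groups}(i), $d_g(u),p_g(u)\le2p(u)/K$. So $u$ proposes with probability at most $2\gamma$, and the second claim follows from Lemma~\ref{lem:groups}(ii). Moreover, any given proposal of $u$ is defeated with conditional probability at most $d_g(u)\gamma Kx_u\le2\gamma$.

Let $k_c$ be the number of neighbors of $v$ that keep $c$. The slack of $v$ grows by
\[
\sum_{c\notin P(v)}k_c+\sum_{c\in P(v)}(k_c-1)_+ .
\]
Let $W'_c$ and $Y'_c$ be the sums $W_c$ and $Y_c$ restricted to the group of $c$, multiplied by $K$ and $K^2$ respectively. Applying Lemma~\ref{lem:groups}(i) to the sets $P(u)\setminus P(v)$ gives
\[
\sum_{c\notin P(v)}W'_c=\sum_{c\notin P(v)}W_c\pm O(D^{0.71}).
\]
For $c\in P(v)$, the same lemma gives $W'_c=W_c\pm O(D^{-0.28})$ and $Y'_c=Y_c\pm O(D^{-0.28})$. For $Y'_c$ we apply it first to each inner sum and then to the outer sum, using $W_c\le D^{0.01}$.

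We have $\E k_c\ge(1-2\gamma)\gamma W'_c$. Vertices that keep the same color are non-adjacent, so
\[
(1-4\gamma)\gamma^2Y'_c\le\E[k_c(k_c-1)]\le\gamma^2Y'_c,\qquad \E[k_c(k_c-1)(k_c-2)]\le\gamma^3Y'_cW'_c .
\]
By Cauchy--Schwarz,
\[
\E(k_c-1)_+\ \ge\ \frac{\E[k_c(k_c-1)]^2}{\E[k_c^2(k_c-1)]}\ =\ \Omega\Big(\frac{Y'_c}{1+W'_c}\Big).
\]
For a light color, $Y_c/(1+W_c)\ge Y_c/5$. Now let $W_c>4$. Charge each pair of adjacent or equal vertices of $N_c$ to the one with the smaller palette. Since $|N[u]|\le p(u)$, these ordered pairs have total weight at most $2W_c$. Hence $Y_c\ge W_c^2-2W_c$, and $Y_c/(1+W_c)=\Omega(W_c)$.

The expected gain is therefore $\Omega(h+Y)-O(D^{0.72})$. Group $g$ contributes a gain between $0$ and $|N_g|$ that depends only on $\sigma_g$. Lemma~\ref{lem:groups}(ii) and $s(v)\ge D^{0.99}$ finish the proof.
\end{proof}

\subsection{Coloring from pivots}

The \emph{pivot trial} runs in groups on the residual instance. Each vertex $z$ draws a hash value and, from an independent short seed, a shift $r_z$ modulo $p_g(z)$. The \emph{pivot} of $u$ is the vertex of smallest hash value in its closed neighborhood within the group. Suppose that the pivot is $z$ and that $u$ is the $j$-th vertex of the closed neighborhood of $z$ within the group. Then $u$ proposes the color in position $j+r_z \bmod p_g(z)$ of the group palette of $z$. It keeps this color if the color is in its own palette and no neighbor proposes it.

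For adjacent $u,u'$, let
\[
\delta(u,u')=\min\big\{1,\ x_u\big(|N[u]\sd N[u']|+|P(u)\sd P(u')|\big)\big\}.
\]
Put $\iota(u)=x_u\sum_{u'\in N(u)}\delta(u,u')$ if $d(u)\ge p(u)/2$, and $\iota(u)=1$ otherwise.

\begin{lemma}\label{lem:pivot}
With high probability, after the pivot trial $v$ has degree $O\big(\sum_{u\in N}\iota(u)+D^{0.96}\big)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:groups}, it suffices to show that an uncolored $u\in N$ with $d(u)\ge p(u)/2$ fails with probability $O(\iota(u)+\eta)$, where $\eta=D^{-0.29}$.

Let $q=p(u)/K$. By Lemmas~\ref{lem:groups}(i) and~\ref{lem:gen}, we have $q/4\le d_g(u)\le p_g(u)\le2q$. Because slacks are large, $p_g(z)>d_g(z)$ for all $z$ near $u$. So vertices with the same pivot propose different colors. The residual palettes of $u$ and $u'$ differ only in $P(u)\sd P(u')$ and in the colors used on $N[u]\sd N[u']$. Hence, if $\delta(u,u')<1$, then within the group both their palettes and their closed neighborhoods differ in $O(q(\delta(u,u')+\eta))$ elements.

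A given member of an $m$-element set has the smallest hash value with probability $O(1/m)$ (cf.\ \cite{Ind01}). Indeed, condition on its value, scaled to $\theta\in[0,1]$. By the fourth moment, no other member is below $\theta$ with probability $O(\min\{1,(m\theta)^{-2}\})$, and we integrate over $\theta$.

The vertex $u$ can fail in two ways.
\begin{itemize}
\item \emph{Its pivot $z$ has $p_g(z)<q/8$, or its proposal lies outside its own palette.} This is impossible for $z=u$. Any other $z$ is the pivot with probability $O(1/q)$. Given $z$, the failure has probability $O(\delta(u,z)+\eta)$, since $p_g(z)<q/8$ forces $\delta(u,z)=\Omega(1)$.
\item \emph{Its pivot has $p_g(z)\ge q/8$, and a neighbor $u'$ with another pivot makes the same proposal.} The pivots differ only if the minimum over the two closed neighborhoods lies in their symmetric difference. This has probability $O(\delta(u,u')+\eta)$. The proposals then agree with probability at most $8/q$.
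\end{itemize}
The total is $O(1/q)\sum_{u'\in N(u)_g}(\delta(u,u')+\eta)$, which is $O(\iota(u)+\eta)$ by Lemma~\ref{lem:groups}(i).
\end{proof}

\subsection{The slack inequality}\label{sec:ineq}

We now compare the two trials. The following lemma is deterministic.

\begin{lemma}\label{lem:ineq}
For every vertex $v$, we have $\sum_{u\in N(v)}\iota(u)=O(\Gamma_v)$.
\end{lemma}

\begin{proof}
Let $\kappa(u,u')=2|P(u)\cap P(u')|/(p(u)+p(u'))$, so that $1-\kappa(u,u')=|P(u)\sd P(u')|/(p(u)+p(u'))$. For $u\in N$, define
\begin{align*}
a(u)&=1-x_u\sum_{u'\in N[u]\cap N}\kappa(u,u')\\
&=x_u\Big(p(u)-|N[u]|+|N[u]\setminus N|+\sum_{u'\in N[u]\cap N}(1-\kappa(u,u'))\Big),\\
m(u)&=|\{y\in N\setminus N[u]:\kappa(u,y)\ge3/4\}|,\qquad b(u)=\min\{1,x_um(u)\}.
\end{align*}
We bound $\sum a(u)$ and $\sum b(u)$ by $\Gamma_v$, and then bound $\sum\iota(u)$ by these two sums.

\emph{The sum of $a$.} The difference $W_c^2-Y_c$ is the weight of the ordered pairs of adjacent or equal vertices in $N_c$. Also $|P(u)\cap P(u')|\,x_ux_{u'}=\kappa(u,u')(x_u+x_{u'})/2$. By symmetry,
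\[
\sum_c(W_c^2-Y_c)=\sum_{u\in N}(1-a(u))=d(v)-\sum_{u\in N}a(u).
\]
All terms on the left are non-negative, and there are at most $p(v)$ light colors. Therefore
\[
d(v)-\sum_{u\in N}a(u)+Y\ \ge\sum_{c\text{ light}}W_c^2\ \ge\sum_{c\text{ light}}(2W_c-1)\ \ge\ 2(d(v)-h)-p(v).
\]
This gives $\sum_ua(u)\le s(v)+2h+Y$.

\emph{The sum of $b$.} If more than a tenth of $P(u)$ is not light, then $u$ contributes at least $1/10$ to $h$. Suppose otherwise. Each $y$ counted by $m(u)$ has $p(y)\le\frac53p(u)$ and shares at least $0.6p(u)$ colors with $u$, of which at least $0.5p(u)$ are light. So the ordered pair $(u,y)$ contributes at least $0.3x_u$ to $Y$. Hence $\sum_ub(u)\le10h+4Y$.

\emph{The sum of $\iota$.} If $d(u)<p(u)/2$, then $a(u)\ge1/3$ and $\iota(u)\le3a(u)$. For the other vertices, call a neighbor $u'$ of $u$ \emph{close} if $u'\in N$ and $\kappa(u,u')\ge0.9$. At most $10a(u)p(u)$ neighbors are not close, and they contribute at most $10a(u)$ to $\iota(u)$.

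Let $u'$ be close to $u$. Then $p(u')/p(u)\in[9/11,11/9]$. Consider $y\in N[u']\setminus N[u]$. If $y$ is close to $u'$, then
\[
|P(u)\sd P(y)|\le0.1(p(u)+p(y))+0.2p(u')\le\tfrac14(p(u)+p(y)),
\]
so $y$ is counted by $m(u)$. Thus $|N[u']\setminus N[u]|\le10a(u')p(u')+m(u)$, and the same holds with $u$ and $u'$ exchanged. It follows that
\[
\delta(u,u')=O\big(1-\kappa(u,u')+a(u)+b(u)+a(u')+b(u')\big).
\]
Multiply by $x_u=\Theta(x_{u'})$ and sum over all close pairs. Each vertex has fewer neighbors than colors, so the total is $O\big(\sum_u(a(u)+b(u))\big)=O(\Gamma_v)$.
\end{proof}

Since $\Gamma_v\ge D^{0.99}$, Lemmas~\ref{lem:gen}--\ref{lem:ineq} show that after the two trials $d(v)=O(s(v))$ with high probability.

\subsection{Increasing the ratio of slack to degree}

From now on the notation refers to the current instance. We hash the vertices into a sufficiently large constant number of classes and color the classes one after another. By Lemma~\ref{lem:tail}, with high probability a vertex satisfies the following invariant in the sub-instance of its class.

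\paragraph{Invariant:} $s(v)\ge\max\{1000\,d(v),\ D^{0.99}\}$.

\medskip
Further coloring preserves the invariant. Let $L=\lfloor\log^{1/6}D\rfloor$. \emph{Sampled greedy} runs in each group as follows.
\begin{enumerate}
\item Each vertex $u$ fills $L$ slots with random colors from its group palette. It discards a slot if more than $L/40$ slots of its neighbors have the same color. Let $S(u)$ be the set of remaining colors. Two neighbors \emph{conflict} if their sets intersect. The conflict graph has degree at most $L^2/40$.
\item Using an independent short seed, each vertex draws a time in $\{1,\dots,L^5\}$. A vertex does nothing if a conflicting vertex has the same time.
\item For each time $\tau$, the seed contains an independent uniform number $\xi_\tau$ of $\lceil2\log L\rceil$ bits. If at its time $\tau$ the vertex $u$ has $m\ge L/4$ colors in $S(u)$ that no neighbor has taken, it takes the one in position $\xi_\tau\bmod m$.
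\end{enumerate}

\begin{lemma}\label{lem:greedy}
Sampled greedy costs $O(\log D)$. If the invariant holds on $N(v)$, then with high probability it leaves $v$ with degree $O(d(v)/L+D^{0.96})$.
\end{lemma}

\begin{proof}
The seed has $O(\log D+L^5\log L)=O(\log D)$ bits. The conflict graph is given by a simple rule, and its ports have $O(\log L)$ bits. We find the outcome at a vertex by recursing on the conflicting vertices with earlier times. There are at most $L^5$ frames, each holding $O(1)$ ports and an $L$-bit mask. This is $O(\log D)$ bits in total.

It remains to show that $u\in N(v)$ fails with probability $O(1/L)$. By Lemma~\ref{lem:groups}(i), $p_g(u)\ge600\,d_g(u)$. Let the \emph{load} of a color be the sum of $1/p_g(y)$ over the neighbors $y$ of $u$ in the group that have this color. The average load in the palette of $u$ is at most $1/600$, so less than a seventh of these colors have load above $1/80$. By Chebyshev's inequality, more than $L/4$ slots get such colors with probability $O(1/L)$. Again by Chebyshev's inequality, a slot whose color has load at most $1/80$ is discarded with probability at most $80/L$. By Markov's inequality, more than $L/4$ such slots are discarded with probability $O(1/L)$. Repeated colors have probability at most $L^2/p_g(u)$. So $|S(u)|\ge L/2$ with probability $1-O(1/L)$.

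With probability at least $1-1/L$, the vertex $u$ and all vertices in conflict with it have distinct times. Fix such sets and times. Given the past, a vertex takes any particular color with probability at most $5/L$. Let $Z$ be the number of neighbors that take a color of $S(u)$. It is a sum of indicators, revealed at distinct times, whose conditional means add up to at most
\[
\frac5L\sum_y|S(u)\cap S(y)|\le\frac5L\cdot\frac{L^2}{40}=\frac L8 .
\]
The corresponding martingale has variance at most $L/8$, so $\Pr[Z\ge L/4]\le8/L$. If $Z<L/4$, then $u$ is colored.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:slack}}

After 13 runs of sampled greedy, with high probability $d(v)=O(s(v)/L^{13}+D^{0.96})$, and so $d(v)\le s(v)/\log^2D$.

In the \emph{multi-trial}, we hash the colors into $R=6\log D$ parts. With high probability each part contains at least $p(v)/(2R)$ colors of $P(v)$. In trial $i$, every vertex uses a short seed $\sigma_i$ to propose a color from part $i$ of its palette. A vertex takes its first proposal that no neighbor shares. For uniform $\sigma_i$, trial $i$ fails at $v$ with probability at most $2Rd(v)/p(v)\le1/4$.

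As in \cite{AKS87}, we let $\sigma_1,\dots,\sigma_R$ be a random walk on a constant-degree expander whose non-trivial normalized eigenvalues have absolute value at most $1/4$. A power of the graph of \cite{GG81} will do, and the walk takes $O(\log D)$ bits. One step of the walk,+followed by restriction to a set of density $1/4$, has operator norm at most $\frac12+\frac14$. So all trials fail with probability at most $(3/4)^{R-1}=O(D^{-2})$.

The algorithm has a constant number of steps. Apart from sampled greedy, they are simple rules with $O(\log D)$-bit seeds. By Lemma~\ref{lem:compose}, the total cost is $O(\log D)$. \qed

\section{List coloring in $O(\log n)$ space}\label{sec:list}

\subsection{Reducing palettes at one scale}

\begin{lemma}\label{lem:reduce}
Let $D\ge\log^{0.1}n$ and $t\ge\log D$. There is a local algorithm \textsc{Reduce}$(D,t)$ of cost $O(t)$ on $D$-instances with the following property. With probability at least $1-2^{-t}$, any given vertex is colored or is left with at most $D^{1/4}$ colors.
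\end{lemma}

\begin{proof}
We first describe one \emph{pass}. Using Lemma~\ref{lem:tail}, sample a set $X$ of vertices at rate $D^{-0.004}$. Apply Theorem~\ref{thm:slack} to the vertices outside $X$ whose slack in $G-X$ is at least $D^{0.99}$. Then apply it to the vertices of $X$ whose slack in the residual instance on $X$ is at least $D^{0.99}$.

Suppose that $v\notin X$ and $p(v)>D^{0.998}$. Either $s(v)\ge p(v)/2$, or with high probability $v$ has $\Omega(D^{0.994})$ neighbors in $X$. In both cases $v$ takes part in the first call. Suppose that $v\in X$ still has more than $D^{0.998}$ colors after the first call. With high probability it has $O(D^{0.996})$ neighbors in $X$, so it takes part in the second call. Hence, with probability $1-O(1/D)$, a vertex is colored or has at most $D^{0.998}$ colors after the pass.

Run passes with the bounds $D,\ D^{0.998},\ D^{0.998^2},\dots$, stopping when the bound is at most $D^{1/4}$. Each pass acts on the vertices whose palettes satisfy its bound. These $O(1)$ passes cost $O(\log D)$ and fail for a given vertex with probability at most $D^{-1/5}$. Repeat them $\lceil5t/\log D\rceil$ times.
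\end{proof}

\subsection{Running all scales on one seed}

Let $D_j=n^{4^{-j}}$ and $t_j=2^{-j}\log n$, so that $\log D_j=2^{-j}t_j$. Let $J$ be the first index with $D_J\le\log^{0.1}n$. The procedure \textsc{Block}$_J$ does nothing. For $j<J$, \textsc{Block}$_j$ is as follows.

\begin{algorithm}[H]
\caption{\textsc{Block}$_j$, on a $D_j$-instance}
\begin{algorithmic}
\State Let $H$ be the set of vertices with more than $D_{j+1}$ colors
\State Let $F$ be the set of vertices that are neither in $H$ nor adjacent to $H$
\State With the same seed, do both of the following:
\State \quad on $H$, run \textsc{Reduce}$(D_j,2t_j)$
\State \quad on $F$, run \textsc{Block}$_{j+1}$ twice, on disjoint parts of the seed
\end{algorithmic}
\end{algorithm}

Give an uncolored vertex the weight $\omega_j=2^{6t_j}$ if $D_{j+1}<p(v)\le D_j$ for some $j<J$. All other vertices have weight zero. Weights never increase. Let $\Phi$ be the total weight.

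\begin{lemma}\label{lem:block}
\textsc{Block}$_j$ has cost $O(t_j)$, and it multiplies $\Phi$ by at most $2^{-t_j}$ in expectation.
\end{lemma}

\begin{proof}
Let $S_j$ be the cost. By Lemmas~\ref{lem:compose} and~\ref{lem:reduce}, there is a constant $C$ with
\[
S_j\le\max\{Ct_j,\ 2S_{j+1}\}+C\log D_j .
\]
Dividing by $t_j=2t_{j+1}$ gives $S_j/t_j\le\max\{C,S_{j+1}/t_{j+1}\}+C2^{-j}$. Hence $S_j\le3Ct_j$.

We prove the second claim by downward induction on $j$. For $j=J$ we have $\Phi=0$. Let $j<J$. A vertex with at most $D_{j+1}$ colors has weight at most $2^{3t_j}=2^{-3t_j}\omega_j$. The set $H$ has at most $|H|D_j\le|H|2^{t_j}$ neighbors. So the expected final weight of $H$ and its neighbors is at most
\[
|H|\,\omega_j\big(2^{-2t_j}+2^{-3t_j}+2^{t_j}2^{-3t_j}\big)\le2^{-t_j}|H|\,\omega_j .
\]
By induction, the expected weight of $F$ is multiplied by at most $(2^{-t_{j+1}})^2=2^{-t_j}$. The outcomes on $H$ and $F$ are correlated, but we only need to add their expectations.
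\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:list}}

Initially $\Phi\le n^7$. Eight runs of \textsc{Block}$_0$ cost $O(\log n)$ and leave $\E\Phi\le1/n$. Positive weights are at least 1, so some seed gives $\Phi=0$. We find the first such seed by exhaustive search. In the residual instance, all palettes and degrees are at most $\log^{0.1}n$.

To finish, we shorten the vertex names in the manner of Linial \cite{Lin92}. Suppose that adjacent vertices have distinct labels in $\{1,\dots,M\}$. Let $q_v$ be the least prime that divides none of the differences between the label of $v$ and the labels of its neighbors. These differences have at most $d(v)\log M$ prime factors in total, which bounds $q_v$. The pairs $(q_v,\ \text{label}\bmod q_v)$ again differ on adjacent vertices. Starting from $M=n$, one step gives at most $\log^4n$ labels, and a second step gives at most $\log^{0.3}n$.

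We color greedily in the order of these labels. The color of a vertex is computed by a recursion of depth at most $\log^{0.3}n$, with $O(\log\log n)$ bits per frame. The whole algorithm is a composition of $O(1)$ logspace functions. \qed

\section{Brooks coloring in $O(\log n)$ space}\label{sec:brooks}

We may assume that $G$ is $\Delta$-regular. Otherwise, take $2\Delta$ copies of $G$ and join the copies of each vertex $v$ by a $(\Delta-d(v))$-regular bipartite graph. The new edges lie in no triangle, so they create no $K_{\Delta+1}$.

Consider a partial $\Delta$-coloring and a set $A$ of uncolored vertices. A vertex of $A$ is a \emph{source} if it has two neighbors of the same color, or an uncolored neighbor outside $A$.

\begin{lemma}[Layering]\label{lem:layer}
If every vertex of $A$ is within constant distance of a source in $G[A]$, then the coloring can be extended to $A$ in logspace.
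\end{lemma}

\begin{proof}
Color $A$ in layers of decreasing distance from the sources. A vertex that is not a source has an uncolored neighbor in a later layer. So each layer is a $(\deg+1)$-list instance, and Theorem~\ref{thm:list} applies.
\end{proof}

We treat three cases: $\Delta=3$, $\Delta\le\log^{3000}n$, and $\Delta>\log^{3000}n$.

\subsection{Cubic graphs}

We use the local lemma for events of constant size. The proof follows Beck \cite{Bec91} and Alon \cite{Alo91}, with the freezing rule of \cite{MR98}.

\begin{lemma}\label{lem:lll}
Fix constants $b$, $d$ and $p\le(16d^3)^{-2}$. We are given $m$ events on independent uniform bits. Each depends on at most $b$ bits, has probability at most $p$, and shares bits with at most $d$ events, itself included. Then an assignment that avoids all events can be found in logspace.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:list}, split the bits into $O(1)$ classes so that no event has two bits in one class. Process the classes in turn, and set all non-frozen bits of the class at random. An event becomes \emph{dangerous} when its conditional probability reaches $\sqrt p$, and its unset bits are then frozen. One bit at most doubles a conditional probability, so all of them end below $2\sqrt p$. By the local lemma, the frozen bits can be set so as to avoid all events.

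Let $k=\lceil\log m\rceil$, and consider $k$ events with disjoint sets of bits. The product of their conditional probabilities is a martingale. So all of them become dangerous with probability at most $p^{k/2}$. Whether they do depends on $O(k)$ bits. With an $O(\log m)$-bit seed from Lemma~\ref{lem:hash}, the probability is therefore at most $2p^{k/2}$.

Join two frozen bits if they occur in a common event. A component with more than $bdk$ bits has more than $dk$ dangerous events, and these are connected in the square of the dependency graph. Greedy selection then gives $k$ dangerous events with disjoint bits that are connected in its cube. There are at most $m(4d^3)^k$ such sets, and $2m(4d^3\sqrt p)^k\le2m4^{-k}<1$ for large $m$. So, for some seed, all components have $O(\log m)$ bits. We search for such a seed, find the components by \cite{Rei08}, and solve each component by exhaustive search.
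\end{proof}

We also use the following theorem of Ghaffari, Hirvonen, Kuhn and Maus \cite{GHKM18}. \emph{There is a randomized \textsf{LOCAL} algorithm that 3-colors every connected $M$-vertex graph of maximum degree 3, other than $K_4$, in $O((\log\log M)^2)$ rounds with probability $1-O(1/M)$.}

\begin{lemma}\label{lem:cubic}
A $K_4$-free graph of maximum degree at most 3 can be 3-colored in logspace.
\end{lemma}

\begin{proof}
We follow the speed-up argument of Chang and Pettie \cite{CP19}. Make the graph cubic, and fix a large constant $M$. Color the components with fewer than $M$ vertices by brute force. On the others, run the above algorithm with parameter $M$, using random identifiers. It takes $T=O((\log\log M)^2)$ rounds. We truncate its randomness to a constant number of bits per vertex, at the price of an additional error of $1/M$. It is then a fixed finite rule.

The $(T+1)$-neighborhood of an edge lies in a connected induced subgraph with exactly $M$ vertices, and that subgraph is a valid input. So the edge is colored improperly with probability $p=O(1/M)$. These events have dependency $d=2^{O(T)}=M^{o(1)}$. For large $M$, Lemma~\ref{lem:lll} applies.
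\end{proof}

\subsection{Polylogarithmic degree}

Let $3\le\Delta\le\log^{3000}n$. We first color all vertices except a scattered set, and then repair that set in three rounds.

\paragraph{Placing tokens.}
We compute a set $U$ of \emph{tokens} at pairwise distance at least 5, such that every vertex is within distance $O(1)$ of $U$ (cf.\ \cite{SEW13}). Color the power $G^4$ with $\Delta^4+1$ colors by Theorem~\ref{thm:list}. Write these colors with $O(1)$ digits in base $\lceil\sqrt{\log n}\rceil$, and process the digits in turn, starting with $U=V$.

For the current digit, join two vertices of $U$ if they are adjacent in $G^4$ and agree on all later digits. The current digit properly colors this graph. Replace $U$ by the greedy maximal independent set in the order of that digit. This is a recursion of depth $O(\sqrt{\log n})$, with $O(\log\log n)$ bits per frame. Each step increases the distance to $U$ by at most 4, and the final set is independent in $G^4$.

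By Lemma~\ref{lem:layer}, we can now color $V\setminus U$. A token is removed from $U$ as soon as it is colored.

\paragraph{Local repair.}
Each token that can be colored after recoloring at most three of its neighbors is colored in this way. Tokens are far apart, so they can all do this at once. A surviving token $v$ has three properties.
\begin{enumerate}
\item[(a)] Its neighbors have all $\Delta$ colors, once each.
\item[(b)] No neighbor $y$ of $v$ has two neighbors of the same color. Otherwise $v$ could take the color of $y$, and $y$ would have a free color.
\item[(c)] $N(v)$ has no induced path $u,y,x$.
\end{enumerate}
To see (c), uncolor $u,y,x$. Then $u$ and $x$ have at least two available colors, and $y$ and $v$ have at least three. Trim the list of $v$ to three. If $u$ and $x$ share an available color, give it to both. Otherwise one of them has a color outside the list of $v$; use it, and color the other one. In both cases we can then color $y$, and finally $v$.

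\paragraph{Regrouping.}
For $r\in\{0,1,2\}$, consider the disjoint triples $B=\{i,i+1,i+2\}$ with $1\le i\le\Delta-2$ and $i\equiv r\pmod 3$. A token is \emph{assigned} to the first triple $B$, if there is one, for which its three neighbors with colors in $B$ do not form a triangle.

\begin{lemma}\label{lem:regroup}
After a local repair, we can compute in logspace a partial coloring in which exactly the unassigned tokens are uncolored, and their neighbors have the same colors as before.
\end{lemma}

\begin{proof}
Let $G_B$ be the graph induced by the vertices with colors in $B$ and the tokens assigned to $B$. It consists of four independent classes, and it has no $K_4$. For $j=1,\dots,4$, remove from each $G_B$ the vertices of its $j$-th class that currently have at least four neighbors in $G_B$, and uncolor them. Let $A_j$ be the set removed in step $j$, over all $B$.

What remains of $G_B$ has maximum degree at most 3. Use Lemma~\ref{lem:cubic} to recolor, with the colors of $B$, those of its components that contain a token. Then color $A_1,\dots,A_4$ in this order by Lemma~\ref{lem:layer}. Every vertex of $A_j$ is a source: it has a neighbor in a later set $A_{j'}$, or it has four neighbors with colors in one triple.

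Let $v$ be an unassigned token. For each $B$, its three neighbors in $G_B$ form a triangle. By (b), and because tokens are far apart, this triangle is a whole component of $G_B$. It is therefore neither removed nor recolored.
\end{proof}

For $r=0,1,2$, we run a local repair and then apply Lemma~\ref{lem:regroup}. If a token $v$ survives all three rounds, then the colors on $N(v)$ have never changed. Its neighbors with any three consecutive colors form a triangle, so $N(v)$ is connected. By (c), $N(v)$ is a clique, and so $N[v]$ is a $K_{\Delta+1}$. Hence no token survives.

\subsection{Large degree}

Let $\Delta>\log^{3000}n$. We use a simple form of the sparse--dense decomposition (cf.\ \cite{HSS16}).

\paragraph{Clusters.}
Let $\zeta_v=\frac1\Delta\sum_{u\in N(v)}|N(v)\setminus N(u)|$, and call $v$ \emph{dense} if $\zeta_v\le\Delta/100$. Suppose that two dense vertices $v,w$ have at least $\Delta/2$ common neighbors. By regularity, every common neighbor $u$ satisfies
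\[
|N(v)\setminus N(w)|\le|N(v)\setminus N(u)|+|N(w)\setminus N(u)| .
\]
Averaging over $u$ gives $|N(v)\setminus N(w)|\le2(\zeta_v+\zeta_w)\le\Delta/25$. So having at least $\Delta/2$ common neighbors is an equivalence relation on the dense vertices. For the first vertex $w$ of each class, define the \emph{cluster}
\[
C_w=\{u:|N(u)\cap N(w)|\ge0.8\Delta\}.
\]
Clusters are disjoint, and they contain all dense vertices. By Markov's inequality, $|N(w)\setminus C_w|\le5\zeta_w\le\Delta/20$. Counting inside $N(w)\cap C_w$ gives three facts:
\begin{itemize}
\item every vertex of a cluster has at least $0.75\Delta$ neighbors in it;
\item any two vertices of a cluster have at least $0.55\Delta$ common neighbors in it;
\item every vertex outside a cluster has at least $0.15\Delta$ non-neighbors in it.
\end{itemize}

A cluster is \emph{easy} if it is not a clique. In a cluster $C$ that is a clique, every vertex has $e_C=\Delta+1-|C|\ge1$ neighbors outside $C$. Such a cluster is \emph{narrow} if fewer than $\Delta^{0.2}$ outside vertices are adjacent to it, and \emph{wide} otherwise.

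Let $C$ be narrow. Then $e_C<\Delta^{0.2}$, and some outside vertex $x_C$ has at least $0.95\Delta^{0.8}$ neighbors in $C$. In particular, $x_C$ lies in no narrow cluster. At most $\Delta^{0.4}$ vertices of $C$ have a neighbor in another narrow cluster. Choose $u_C\in C\setminus N(x_C)$ with no such neighbor, and choose $z_C\in C\cap N(x_C)$.

Let $Z$ consist of the easy clusters, the narrow clusters, and the vertices $x_C$. We color $Z$ last.

\begin{lemma}\label{lem:outside}
The set $V\setminus Z$ can be colored in logspace.
\end{lemma}

\begin{proof}
We sparsify once more, now using Lemma~\ref{lem:tail} with $\ell=\log n$. This allows a union bound over $n^{O(1)}$ statements. Let $m=\Theta(\Delta^{0.01})$ be a power of two. Each vertex joins each of $m$ groups with probability $1/(2m)$, and joins no group with probability $1/2$. Each group owns $q=\lfloor\Delta/m\rfloor$ colors, and every vertex has at most $q$ neighbors in each group.

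Using the short seed of its group, each grouped vertex outside $Z$ proposes, with probability $1/10$, a uniform color of the group. It keeps the color if no neighbor proposes it. Let $A$ be the set of uncolored vertices outside $Z$. We show that with positive probability every vertex of $A$ is a source or is adjacent to one.

\emph{Vertices in no cluster.} Such a vertex $v$ is not dense. If it has a neighbor in $Z$, we are done. Otherwise $N(v)$ has $\Omega(\Delta^2)$ non-adjacent pairs. Applying Lemma~\ref{lem:tail} to each vertex's non-neighbors in $N(v)$, and then to the sum, shows that each group contains $\Omega(q^2)$ of these pairs. Fix a color of the group. For each such pair $u,x$, consider the event that $u$ and $x$ propose this color and no other vertex of $N(v)\cup N(u)\cup N(x)$ does. These events are disjoint, and each has probability $\Omega(1/q^2)$. So each group gives $v$ a repeated color with constant probability.

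\emph{Wide clusters.} Let $C$ be wide. If $C$ meets $Z$, then all its vertices in $A$ are sources, so assume that it does not. The edges leaving $C$ contain a matching of size $\Delta^{0.1}/2$. Otherwise, by K\"onig's theorem, they would have a vertex cover of smaller size. Some vertex of $C$ would lie outside that cover, giving $e_C<\Delta^{0.1}/2$, and $C$ would be narrow.

By Lemma~\ref{lem:tail}, for each group there is a matching edge $zx$ such that $z\in C$ is in no group and $x$ is in this group. The vertex $z$ stays uncolored, and it is adjacent to the rest of $C$. If $x\in Z$, then $z$ is a source. Otherwise, the group contains $\Omega(q)$ vertices $u\in C\setminus N(x)$. For each such $u$ and each color $c$ of the group, consider the event that $u$ and $x$ propose $c$ and none of their neighbors does. These $\Omega(q^2)$ events are disjoint, because $C$ is a clique, and each has probability $\Omega(1/q^2)$. So each group makes $z$ a source with constant probability.

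In both cases, the success of a group depends only on its own seed. We generate the $m$ group seeds by Lemma~\ref{lem:tail}. Then $\Omega(m)-m^{0.6}>0$ groups succeed, except with probability $n^{-2}$. The whole seed has $O(\log n)$ bits. We search for a seed that works everywhere, and then apply Lemma~\ref{lem:layer} to $A$.
\end{proof}

\begin{lemma}\label{lem:inside}
Any proper $\Delta$-coloring of $V\setminus Z$ can be extended to $Z$ in logspace.
\end{lemma}

\begin{proof}
\emph{Narrow clusters.} For each $x$ that lies in no easy cluster and equals $x_C$ for some $C$, merge $x$ with all the vertices $u_C$ for which $x_C=x$. By the choice of $u_C$, the merged vertices are pairwise non-adjacent.

We count the edges from the merged set to vertices that are colored or belong to other merged sets. For each of its clusters $C$, the vertex $u_C$ contributes at most $e_C<\Delta^{0.2}$ such edges. On the other hand, $x$ has at least $0.95\Delta^{0.8}$ neighbors in $C$, and these are neither colored nor merged. So there are fewer than $\Delta$ such edges. The merged sets thus form a $(\deg+1)$-list instance, which we color by Theorem~\ref{thm:list}.

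Now each $z_C$ either has two neighbors $u_C,x_C$ of the same color, or has the uncolored neighbor $x_C$ in an easy cluster. Lemma~\ref{lem:layer} colors the rest of the narrow clusters.

\emph{Easy clusters.} These are still entirely uncolored. In each of them, merge two non-adjacent vertices. A merged pair has at most $\Delta/2$ neighbors outside its cluster, so Theorem~\ref{thm:list} colors all the pairs. A common neighbor of the pair inside the cluster is now a source. Every other uncolored vertex of the cluster shares an uncolored neighbor with this source. Lemma~\ref{lem:layer} finishes the coloring.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:brooks}}

The regrouping algorithm handles $3\le\Delta\le\log^{3000}n$, with Lemma~\ref{lem:cubic} as its base case. Lemmas~\ref{lem:outside} and~\ref{lem:inside} handle all larger $\Delta$. In each case the algorithm composes a number of logspace functions that depends on neither $n$ nor $\Delta$. So it runs in $O(\log n)$ space. \qed

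\section{Conclusions}

We have shown that Brooks coloring and $(\deg+1)$-list coloring can be solved in deterministic logspace on all graphs. Sparsification with bounded independence makes the cost of a coloring step proportional to the logarithm of the palette size, and all scales can then share one seed. The argument of Lemma~\ref{lem:block} uses little that is specific to coloring, and it may apply to other problems that have such a step.

We do not obtain such a step for maximal independent set. Nor do we treat the list version of Brooks' theorem, since our regrouping relies on all vertices having the same palette.

\begin{thebibliography}{99}\small
\bibitem{ACN08} N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. \emph{J. ACM}, 2008.
\bibitem{AKS87} M. Ajtai, J. Koml\'os, E. Szemer\'edi. Deterministic simulation in LOGSPACE. \emph{STOC}, 1987.
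\bibitem{Alo91} N. Alon. A parallel algorithmic version of the local lemma. \emph{Random Struct. Algorithms}, 1991.
\bibitem{AGHP92} N. Alon, O. Goldreich, J. H{\aa}stad, R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Struct. Algorithms}, 1992.
\bibitem{ACK19} S. Assadi, Y. Chen, S. Khanna. Sublinear algorithms for $(\Delta+1)$ vertex coloring. \emph{SODA}, 2019.
\bibitem{AKM22} S. Assadi, P. Kumar, P. Mittal. Brooks' theorem in graph streams. \emph{STOC}, 2022.
\bibitem{Bec91} J. Beck. An algorithmic approach to the Lov\'asz local lemma I. \emph{Random Struct. Algorithms}, 1991.
\bibitem{BR94} M. Bellare, J. Rompel. Randomness-efficient oblivious sampling. \emph{FOCS}, 1994.
\bibitem{BRS21} A. Biswas, V. Raman, S. Saurabh. Approximation in (poly-) logarithmic space. arXiv:2008.04416.
\bibitem{Bro41} R. L. Brooks. On colouring the nodes of a network. \emph{Proc. Cambridge Philos. Soc.}, 1941.
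\bibitem{CFGUZ19} Y.-J. Chang, M. Fischer, M. Ghaffari, J. Uitto, Y. Zheng. The complexity of $(\Delta+1)$ coloring in congested clique, massively parallel computation, and centralized local computation. \emph{PODC}, 2019.
\bibitem{CLP18} Y.-J. Chang, W. Li, S. Pettie. An optimal distributed $(\Delta+1)$-coloring algorithm? \emph{STOC}, 2018.
\bibitem{CP19} Y.-J. Chang, S. Pettie. A time hierarchy theorem for the LOCAL model. \emph{SIAM J. Comput.}, 2019.
\bibitem{CDP20a} A. Czumaj, P. Davies, M. Parter. Graph sparsification for derandomizing massively parallel computation with low space. \emph{SPAA}, 2020.
\bibitem{CDP20b} A. Czumaj, P. Davies, M. Parter. Simple, deterministic, constant-round coloring in the congested clique. \emph{PODC}, 2020.
\bibitem{CDP21} A. Czumaj, P. Davies, M. Parter. Improved deterministic $(\Delta+1)$-coloring in low-space MPC. \emph{PODC}, 2021.
\bibitem{EPS15} M. Elkin, S. Pettie, H.-H. Su. $(2\Delta-1)$-edge-coloring is much easier than maximal matching in the distributed setting. \emph{SODA}, 2015.
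\bibitem{FGG23} M. Fischer, J. Giliberti, C. Grunau. Deterministic massively parallel symmetry breaking for sparse graphs. \emph{SPAA}, 2023.
\bibitem{FHM23} M. Fischer, M. M. Halld\'orsson, Y. Maus. Fast distributed Brooks' theorem. \emph{SODA}, 2023.
\bibitem{GG81} O. Gabber, Z. Galil. Explicit constructions of linear-sized superconcentrators. \emph{J. Comput. Syst. Sci.}, 1981.
\bibitem{GGJ20} M. Ghaffari, C. Grunau, C. Jin. Improved MPC algorithms for MIS, matching, and coloring on trees and beyond. \emph{DISC}, 2020.
\bibitem{GHKM18} M. Ghaffari, J. Hirvonen, F. Kuhn, Y. Maus. Improved distributed $\Delta$-coloring. \emph{PODC}, 2018.
\bibitem{GJ26} M. Ghaffari, C. Jiang. True work-efficiency in parallel derandomization. arXiv:2608.21987.
\bibitem{HS90} P. Hajnal, E. Szemer\'edi. Brooks coloring in parallel. \emph{SIAM J. Discrete Math.}, 1990.
\bibitem{HKNT22} M. M. Halld\'orsson, F. Kuhn, A. Nolin, T. Tonoyan. Near-optimal distributed degree+1 coloring. \emph{STOC}, 2022.
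\bibitem{HSS16} D. G. Harris, J. Schneider, H.-H. Su. Distributed $(\Delta+1)$-coloring in sublogarithmic rounds. \emph{STOC}, 2016.
\bibitem{HM26} C. Hutton, A. Melrod. Truly work-efficient parallel deterministic $(\Delta+1)$-coloring and maximal independent set. arXiv:2608.08296.
\bibitem{Ind01} P. Indyk. A small approximately min-wise independent family of hash functions. \emph{J. Algorithms}, 2001.
\bibitem{KN88} M. Karchmer, J. Naor. A fast parallel algorithm to color a graph with $\Delta$ colors. \emph{J. Algorithms}, 1988.
\bibitem{Kar89} H. J. Karloff. An NC algorithm for Brooks' theorem. \emph{Theor. Comput. Sci.}, 1989.
\bibitem{KR90} R. M. Karp, V. Ramachandran. Parallel algorithms for shared-memory machines. \emph{Handbook of Theoretical Computer Science}, Vol.~A, 1990.
\bibitem{Lin92} N. Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 1992.
\bibitem{Lov66} L. Lov\'asz. On decomposition of graphs. \emph{Studia Sci. Math. Hungar.}, 1966.
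\bibitem{Lub86} M. Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 1986.
\bibitem{Lub93} M. Luby. Removing randomness in parallel computation without a processor penalty. \emph{J. Comput. Syst. Sci.}, 1993.
\bibitem{MR98} M. Molloy, B. Reed. Further algorithmic aspects of the local lemma. \emph{STOC}, 1998.
\bibitem{NN93} J. Naor, M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.}, 1993.
\bibitem{PS95} A. Panconesi, A. Srinivasan. The local nature of $\Delta$-coloring and its algorithmic applications. \emph{Combinatorica}, 1995.
\bibitem{Rei08} O. Reingold. Undirected connectivity in log-space. \emph{J. ACM}, 2008.
\bibitem{SS96} G. Sajith, S. Saxena. Optimal parallel algorithm for Brooks' colouring bounded degree graphs in logarithmic time on EREW PRAM. \emph{Discrete Appl. Math.}, 1996.
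\bibitem{SEW13} J. Schneider, M. Elkin, R. Wattenhofer. Symmetry breaking depending on the chromatic number or the neighborhood growth. \emph{Theor. Comput. Sci.}, 2013.
\bibitem{SW10} J. Schneider, R. Wattenhofer. A new technique for distributed symmetry breaking. \emph{PODC}, 2010.
\end{thebibliography}

\end{document}
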